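\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\tB}{\tilde B}
\newcommand{\sma}{\wedge}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{The Spectrum $eo_{p-1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The connective higher real $K$-theory $eo_{p-1}$ proposed by Gorbounov, Hopkins, and Mahowald exists at every odd prime and is unique as an $A_\infty$ ring spectrum. It admits an $E_\infty$ structure exactly when $p\le 7$.
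\end{abstract}

\maketitle

\section{Introduction}

The higher real $K$-theory $EO_{p-1}$ of Hopkins and Miller is the spectrum of homotopy fixed points of a maximal finite group acting on Lubin--Tate theory of height $p-1$. It detects a good deal of the stable stems, but it is periodic and its homotopy groups are very large. At the primes $2$ and $3$ it has a connective counterpart of finite type, namely $ko$ and $tmf$. At the prime $3$ this counterpart is governed by the cubic curves $y^2=f(x)$, singular ones included.

Gorbounov, Hopkins, and Mahowald proposed that the curves
\[
y^{p-1}=f(x)=x^p+a_1x^{p-1}+\dots+a_p
\]
should play the same role at every odd prime; see \cite{GM,Hill}. These curves and the substitutions $x\mapsto x+r$ are represented by the Hopf algebroid
\[
A=\bZ_{(p)}[a_1,\dots,a_p],\qquad \Gamma=A[r],\qquad |a_i|=2i(p-1),\quad |r|=2(p-1).
\]
The differential $dx/y$ defines a one-dimensional formal group, and this makes the associated stack $\cX$ affine over the moduli stack of formal groups. Thus $\cX$ corresponds to an $MU_*MU$-comodule algebra $\Lambda$. By a \emph{model of $eo_{p-1}$} we mean a connective $p$-local ring spectrum $R$ with $MU_*R\cong\Lambda$ as comodule algebras.

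At $p=3$, the spectrum $tmf_{(3)}$ is a model \cite{Mathew}. Hill \cite{Hill} calculated the homotopy groups that $eo_4$ would have at $p=5$. Lurie's theorem \cite{BL,Davies} produces a periodic $p$-complete theory from the smooth curves, but does not apply at the singular ones. As far as we know, no model has been constructed at any prime $p\ge5$.

\begin{thm}\label{main}
At every odd prime there is an $A_\infty$ model $eo_{p-1}$, and any two are equivalent as $A_\infty$ ring spectra. It is homotopy commutative. Restriction to the deformations of the curve $y^{p-1}=x^p-x$ is realized by an $A_\infty$ map $eo_{p-1}\to EO_{p-1}$.
\end{thm}

Change of rings gives the first statement of the following corollary. The second, an analogue of the equivalence $ko\sma C\eta\simeq ku$, comes out of the construction.

\begin{cor}\label{wood}
The Adams--Novikov $E_2$ page of $eo_{p-1}$ is $\Ext_\Gamma(A,A)$. There is a complex $C$ with $p$ cells such that $\pi_*(eo_{p-1}\sma C)\cong\bZ_{(p)}[a_1,\dots,a_{p-1}]$.
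\end{cor}

Both $ko$ and $tmf$ are $E_\infty$ ring spectra. This part of the analogy survives for exactly two more primes.

\begin{thm}\label{comm}
For $p=3,5,7$, the spectrum $eo_{p-1}$ is an $E_\infty$ ring spectrum. For $p\ge 11$, no model of $eo_{p-1}$ is an $E_7$ ring spectrum.
\end{thm}

Our strategy resembles the one that Basterra and Mandell \cite{BM} used for $BP$: build the multiplication up a Postnikov tower, compute the Quillen homology that controls the $k$-invariants with the bar construction, and show that the obstructions lie in degrees where there is nothing. We use the tower of Goerss and Hopkins \cite{GH,PV} and form the bar construction over the moduli stack of formal groups. There it is fiberwise an exterior algebra on at most $p-1$ generators, and sparseness takes over the role that evenness has in \cite{BM}. The stack $\cX$ has infinite cohomological dimension, but at finite height this is due to one point, and the Quillen homology vanishes at that point.

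Several ideas are borrowed. The vanishing just mentioned is the mechanism of the Hopkins--Miller theorem \cite{Rezk}. Comparing sparseness with cohomological dimension is familiar from chromatic algebraicity \cite{Ps}, although height $p-1$ is outside the range of those theorems. We pass to the connective cover as Mathew \cite{Mathew} does for $tmf$. Testing commutativity with a $K(1)$-local power operation is due to Lawson and Naumann \cite{LN}, and the numerical condition behind Theorem~\ref{comm} is an orbifold condition of the kind studied by Deligne and Mostow \cite{DM}. Other connective theories of higher height include the $E_3$ forms of $BP\langle n\rangle$ \cite{HW}, which are complex oriented, and the $2$-primary theories of \cite{BHSZ}.

\subsection*{Outline}
Section~\ref{obs} reviews the obstruction theory, Section~\ref{geom} describes the stack, and Section~\ref{van} computes the obstruction groups. Section~\ref{pf} proves Theorem~\ref{main} assuming one lemma, which is proved in Section~\ref{gapsec}. Sections~\ref{neg} and~\ref{pos} prove Theorem~\ref{comm}.

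\subsection*{Conventions}
We fix an odd prime $p$ and put
\[
n=p-1,\qquad q=2(p-1).
\]
Spectra are $p$-local, $E$ is Johnson--Wilson theory $E(n)$, and $\cM$ is the moduli stack of formal groups over $\bZ_{(p)}$. Sheaves are quasi-coherent. We view even gradings as $\bG_m$-actions, write $\Sigma$ for the internal shift, and put $H^{s,t}(X,\cF)=H^s(X,\cF\otimes\omega^{t/2})$, omitting $\cF$ when it is $\cO$. The $E$-based Adams spectral sequences of $E$-local spectra converge by the Hopkins--Ravenel theorem \cite[Chapter 8]{Rav}.

\section{Quillen Cohomology of Comodule Algebras}\label{obs}

Let $P$ be a commutative $E_*E$-comodule algebra that is flat over $E_*$. In the derived category of $P$-modules in comodules, form the iterated bar constructions
\[
B^0P=P\otimes_{E_*}P,\qquad B^{m+1}P=P\otimes^{\mathbf L}_{B^mP}P.
\]
These are augmented over $P$, and we write $B^mP=P\oplus\tB^mP$. By \cite[Theorem 1.3]{BMbar}, in the general form given in \cite{Francis}, $\tB^mP$ is the $m$-fold homological suspension of the $E_m$ Quillen homology of $P$ with coefficients in $P$. The $E_m$ Quillen cohomology with coefficients in a $P$-module $M$ in comodules is therefore
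\[
D_m^{s,t}(P;M)=\Ext^{s+m}(\tB^mP,\Sigma^{-t}M).
\]
These groups contain the obstructions to climbing the Postnikov tower of \cite{GH,PV}.

\begin{thm}[\cite{GH,PV}]\label{GH}
Let $m\ge1$.
\begin{enumerate}
\item If $D_m^{t+2,t}(P;P)=0$ for all $t\ge1$, then $P\cong E_*R$ for some $E$-local $E_m$ ring spectrum $R$.
\item Let $R$ and $R'$ be $E_m$ ring spectra with $E_*R=P$, with $R'$ $E$-local, and with $E_*R'$ commutative. A map of comodule algebras $P\to E_*R'$ is realized by an $E_m$ map if $D_m^{t+1,t}(P;E_*R')=0$ for all $t\ge1$. If all the groups $D_m^{s,t}(P;E_*R')$ vanish, then the space of realizations is contractible.
\end{enumerate}
\end{thm}

We also need to compute the homology of homotopy fixed points. Call a map from a Deligne--Mumford stack to $\cM$ \emph{tame} if, at each geometric point of characteristic $p$, the automorphisms acting trivially on the formal group form a group of order prime to $p$.

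\begin{thm}[{\cite[\S4]{MM}}]\label{MM}
Let a finite group $H$ act on an even, weakly periodic, Landweber exact $E_\infty$ ring spectrum $Q$ with $\pi_0Q$ noetherian. If $[\Spec\pi_0Q/H]\to\cM$ is tame, then $K\sma Q^{hH}\simeq(K\sma Q)^{hH}$ for every spectrum $K$.
\end{thm}

\section{Properties of the Moduli Stack}\label{geom}

At the point at infinity of $y^n=f(x)$, use the parameter $z$ with $x=z^{-n}$ and $y=z^{-p}+\cdots$. Then $dx/y=-n\,\ell'(z)\,dz$, where
\[
\ell'(z)=(1+a_1z^n+\dots+a_pz^{pn})^{-1/n}.
\]
Let $F$ be the formal group law over $A\otimes\bQ$ with logarithm $\ell$. The group $\mu_n\subset\bZ_p^\times$ acts on the curve by scaling $y$. Let $\chi$ be the character by which it acts on $dx/y$. The following proposition extends the construction of \cite{GM} to polynomials with multiple roots.

\begin{prop}\label{curves}
Let $f=\prod_{i=1}^d(x-e_i)^{k_i}$ over a torsion free $\bZ_p$-algebra $S$, with $0<k_i<n$ and with $e_i-e_j$ invertible for $i\neq j$. Let $\mathcal C$ be the smooth projective model of $y^n=f$.
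\begin{enumerate}
\item $H^0(\Omega_{\mathcal C})_\chi$ is free on $dx/y$, and the Kodaira--Spencer map identifies $H^0(\Omega_{\mathcal C})_\chi\otimes H^0(\Omega_{\mathcal C})_{\chi^{-1}}$ with the pullback of the cotangent bundle of $M_{0,d+1}$.
\item If $S$ is $p$-complete, the corresponding summand $\bG$ of the $p$-divisible group of the Jacobian has dimension $1$ and height $d-1$, and its formal group is given by $F$.
\end{enumerate}
\end{prop}

\begin{proof}
The curve is a tame $\mu_n$-cover of $\mathbb P^1$, and $\chi$ is ramified at each of the $d+1$ branch points. So $H^1_{dR}(\mathcal C)_\chi$ has rank $d-1$. Since $k_i<n$, a form $g(x)\,dx/y$ is regular away from infinity exactly when $g$ is a polynomial. It is regular at infinity as well exactly when $g$ is constant. By duality, $H^0(\Omega)_{\chi^{-1}}$ has rank $d-2$.

The Kodaira--Spencer map is multiplication into the invariant quadratic differentials, which form the cotangent space of $M_{0,d+1}$. Multiplication by $dx/y$ is injective on each fiber and both ranks are $d-2$. This proves (1), and gives the dimension and height in (2).

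The Abel--Jacobi map based at infinity, followed by the projection to the formal group of $\bG$, pulls an invariant differential back to $dx/y$. It therefore makes $z$ a coordinate with logarithm $\ell$.
\end{proof}

In particular, $F$ is integral over the $p$-completion of $A[\mathrm{disc}(f)^{-1}]$. The discriminant is nonzero modulo $p$, so $F$ is defined over $A$. From the formula for $\ell'$ we have $v_1\equiv a_1$ modulo $p$.

Translation by $r$ gives the strict isomorphism $z(1+rz^n)^{-1/n}$, so we get a map from $\cX=[\Spec A/\bG_a\rtimes\bG_m]$ to $\cM$. The coefficient of $z^p$ in this isomorphism is a unit times $r$. Any strict change of coordinates therefore has a unique translate with no $z^p$ term. It follows that $\cX\to\cM$ is affine, with
\[
\Lambda\cong A[b_i\mid i\ge1,\ i\ne n].
\]

Let $X\subset\cX$ be the complement of $V(p,a_1,\dots,a_n)$. The points removed are the translates of $x^p$ in characteristic $p$, where $F$ is additive. Let $X^\circ\subset X$ be the locus where $f$ is separable, and let $X_h$ be the locus where $p,v_1,\dots,v_{h-1}$ vanish and $v_h$ is invertible.

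\begin{prop}\label{strata}
The map $X\to\cM$ is flat, and every point of $X$ has height at most $n$. For $1\le h\le n$, $X_h$ is a smooth Deligne--Mumford stack over $\bF_p$ of dimension $n-h$.
\end{prop}

\begin{proof}
Consider a point of $X$ over an algebraically closed field $k$ of characteristic $p$, with $d\ge2$ distinct roots of multiplicities $k_i$. We claim that its height $h$ is at most $n$, and that $p,v_1,\dots,v_{h-1}$ is part of a regular system of parameters of $A\otimes W(k)$ at this point.

If $d=2$, then $a_1=-k_1(e_1-e_2)\ne0$, so $h=1$ and the claim is clear. If $d\ge3$, then each $k_i$ is less than $n$. Deform the $d$ roots over a power series ring $S$ in $d$ variables over $W(k)$, keeping the multiplicities fixed. Proposition~\ref{curves} shows that $h\le d-1\le n$ and that $S$ is formally smooth over the deformation ring of $\bG$. That ring is formally smooth over the Lubin--Tate ring of the formal group. So $p,v_1,\dots,v_{h-1}$ are independent in $\mathfrak m/\mathfrak m^2$ for $S$, and hence for $A\otimes W(k)$.

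The claim gives smoothness and the dimension of $X_h$, and it gives flatness by Landweber's criterion. Finally, $X_h\to\cM$ is representable and formal groups of finite height have no infinitesimal automorphisms, so $X_h$ is Deligne--Mumford.
\end{proof}

Put $\Lambda_E=E_*\otimes_{MU_*}\Lambda$. By the proposition it is flat over $E_*$, and even $\Lambda_E$-modules in comodules are the same as sheaves on $X$. By $p$-typification, $\Lambda_E$ is a subring of $A\otimes_{BP_*}BP_*BP\otimes_{BP_*}E_*$, so it is concentrated in degrees divisible by $q$.

Next we single out a point. The invariant ideal $J=(p,a_1,\dots,a_{p-2})$ cuts out of $X$ one reduced point $x_0$, represented by $x^p-x$. Its automorphism group is $C_p\rtimes\mu_{n^2}$. The action of $\mu_{n^2}$ shows that its height $h$ satisfies $n^2\mid p^h-1$. This means that $n\mid h$, so $h=n$.

Let $LT$ be the Lubin--Tate theory of this formal group over $\bF_{p^n}$, and put
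\[
G=(C_p\rtimes\mu_{n^2})\rtimes\mathrm{Gal}(\bF_{p^n}/\bF_p),\qquad EO_{p-1}=LT^{hG}.
\]
By Proposition~\ref{strata}, $p,v_1,\dots,v_{n-1}$ are parameters at $x_0$. Completion at $x_0$ is therefore a flat map
\[
u\colon[\Spec\pi_0LT/G]\to X
\]
that is an isomorphism over $x_0$. This map is representable, and $\Spec\pi_0LT\to X$ is affine, so $u$ is affine. By Theorem~\ref{MM}, $E_*EO_{p-1}$ is the sheaf $u_*\cO$.

We say that a complex $\cF$ on $X$ \emph{avoids $x_0$} if $\cF\otimes^{\mathbf L}\cO/J=0$. Since $X$ is integral, the properties of $u$ give an exact sequence
\begin{equation}\label{Q}
0\to\cO\to u_*\cO\to\cQ\to0
\end{equation}
in which $\cQ$ avoids $x_0$.

Finally, choosing a root of $f$ defines a finite flat cover $\pi\colon Y\to X$ of degree $p$. Translating the root to zero identifies $Y$ with $[(\Spec A'\setminus\{\mathfrak m\})/\bG_m]$, where
\[
A'=\bZ_{(p)}[a_1,\dots,a_n],\qquad\mathfrak m=(p,a_1,\dots,a_n).
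\]
The only nonzero cohomology groups of $Y$ are
\begin{equation}\label{Y}
H^{0,*}(Y)=A',\qquad H^{n,*}(Y)=A'/(p^\infty,a_1^\infty,\dots,a_n^\infty),
\end{equation}
and the second lies in negative internal degrees. The sheaf $\pi_*\cO=\cO[x]/f$ is the sheaf of polynomials in $x$ of degree at most $n$. Differentiation gives an exact sequence
\begin{equation}\label{b}
0\to\cO\to\pi_*\cO\xrightarrow{d/dx}\Sigma^q\pi_*\cO\to\Sigma^{pq}\cO\to0,
\end{equation}
whose class we denote by $b\in H^{2,pq}(X)$.

\section{Computation of the Obstruction Groups}\label{van}

We first show that complexes avoiding $x_0$ behave as though $X$ had global dimension $n$.

\begin{lem}\label{dim}
Let $\cF$ be a bounded complex on $X$ with homology in degrees at most $d$, and let $\cN$ be a sheaf. If either $\cF$ or $\cN$ avoids $x_0$, then $\Ext^i(\cF,\cN)=0$ for $i>d+n$.
\end{lem}

\begin{proof}
The ring $A'$ is regular, and its homogeneous primes other than $\mathfrak m$ have height at most $n$. So sheaves on $Y$ have injective dimension at most $n$, and
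\[
\Ext^i_X(\cF,\Sigma^t\cN\otimes\pi_*\cO)=\Ext^i_Y(\pi^*\cF,\Sigma^t\pi^*\cN)=0
\]
for $i>d+n$ and all $t$. By \eqref{b}, multiplication by $b$ is injective on $\Ext^i(\cF,\Sigma^t\cN)$ for $i>d+n$. It remains to show that $b$ acts nilpotently.

Let $j\colon U\to X$ be the complement of $x_0$. It has a finite stratification by the stacks associated with the comodule algebras
\[
p^{-1}A\qquad\text{and}\qquad a_i^{-1}A/(p,a_1,\dots,a_{i-1}),\quad 1\le i\le p-2.
\]
On the first, translation sends $a_1$ to $a_1+pr$. On the others it sends $a_{i+1}$ to $a_{i+1}-ia_ir$. Each stratum is thus the quotient of an affine scheme by $\bG_m$, and has no higher cohomology. The Cousin resolution of $\cO_U$ for the sequence $p,a_1,\dots,a_{p-2}$ now shows that $H^{s,*}(U)=0$ for $s\ge n$. So a power of $b$ vanishes on $U$.

A complex that avoids $x_0$ has no local cohomology along $J$, so it is equivalent to $Rj_*$ of its restriction to $U$. That power of $b$ then acts on it as zero, and hence acts as zero on the Ext groups.
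\end{proof}

\begin{thm}\label{vanish}
\leavevmode
\begin{enumerate}
\item $D_1^{s,t}(\Lambda_E;\Lambda_E)=0$ unless $s<q$ and $q\mid t$.
\item $D_m^{s,t}(\Lambda_E;E_*LT)=0$ for all $m\geq 1$ and all $s,t$.
\end{enumerate}
\end{thm}

\begin{proof}
Regard $B^m\Lambda_E$ as a complex on $X$, and take a geometric point $\Spec k\to X$ of height $h$. Write $X\times_\cM\Spec k=\Spec P$. By flatness, the derived fiber of $B^1\Lambda_E$ at this point has homology $\Tor^P_*(k,k)$.

If $h=0$, then $P$ is polynomial on $n$ generators. If $h>0$, then $\Spec P$ is an inverse limit of finite \'etale covers of $X_h\otimes k$, by Lazard's theorem on isomorphisms of formal groups of height $h$. In both cases, using Proposition~\ref{strata}, $\Tor^P_*(k,k)$ is an exterior algebra on $n-h$ generators of degree one.

All derived fibers of $\tB^1\Lambda_E$ therefore lie in degrees at most $n$. Since $X$ is regular and noetherian, so does its homology; to see this, tensor with the Cousin resolution of the structure sheaf of a smooth cover. At $x_0$ we have $h=n$, so the fiber of $B^1\Lambda_E$ is $k$. By induction the fiber of every $B^m\Lambda_E$ is $k$. Thus $\tB^m\Lambda_E$ avoids $x_0$ for all $m\ge1$.

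Lemma~\ref{dim} now shows that the groups in (1) vanish when $s+1>2n$. They vanish when $q\nmid t$ because $E_*E$ and $\Lambda_E$ are concentrated in degrees divisible by $q$.

By adjunction, the groups in (2) are Ext groups over the local ring $\pi_0LT$, from a complex whose derived fiber at the closed point is zero to a complete module. All such groups vanish.
\end{proof}

\section{Proof of the Main Theorem}\label{pf}

By Theorem~\ref{vanish}(1), $D_1^{s,t}(\Lambda_E;\Lambda_E)=0$ whenever $s\ge t\ge1$. Theorem~\ref{GH} then gives an $E$-local $A_\infty$ ring spectrum $T$ with $E_*T\cong\Lambda_E$. It also shows that any other is equivalent to $T$, compatibly with these isomorphisms. We define
\[
eo=eo_{p-1}=\tau_{\ge0}T.
\]

By Theorem~\ref{vanish}(2), the $A_\infty$ maps $T\to LT$ realizing $\Spec\pi_0LT\to X$ form a contractible space. The group $G$ acts on this space, and a homotopy fixed point is an $A_\infty$ map $T\to EO_{p-1}$ realizing $\cO\to u_*\cO$. This gives the map in Theorem~\ref{main}. In the next section we use it to prove the following lemma.

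\begin{lem}\label{gap}
$\pi_iT=0$ for $-nq\le i\le-1$.
\end{lem}

Granting the lemma, we compute $MU_*eo$. For a spectrum $K$ with cells in nonnegative even dimensions, let $\mathcal K$ be the pullback to $X$ of the sheaf defined by $MU_*K$. The $E$-based Adams spectral sequence of $T\sma K$ has $E_2=H^{*,*}(X,\mathcal K)$. Its edge homomorphism gives a natural map
\[
\epsilon_K\colon\pi_*(eo\sma K)\to H^{0,*}(X,\mathcal K).
\]

Let $C$ be the $n$-th symmetric power of the cofiber of $\alpha_1$. It is a summand of the smash power because $n<p$, and it has cells in dimensions $0,q,\dots,nq$. The class $\alpha_1$ is represented by $(\eta_Rv_1-v_1)/p$, which pulls back to a unit times $r$. The sheaf associated with $C$ is therefore the sheaf of polynomials of degree at most $n$, that is, $\pi_*\cO$. By \eqref{Y}, the edge homomorphism identifies $\pi_{\ge0}(T\sma C)$ with $A'$.

By Lemma~\ref{gap}, $(\tau_{<0}T)\sma C$ has homotopy only in negative degrees. Hence $eo\sma C\simeq\tau_{\ge0}(T\sma C)$, and $\epsilon_C$ is an isomorphism onto $A'$. This proves the second statement of Corollary~\ref{wood}.

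Attaching a cell to $K$ gives a short exact sequence of the groups $\pi_*(eo\sma C\sma K)$, because they are even. It also gives a short exact sequence of the targets of $\epsilon_{C\sma K}$, because $H^{1,*}(Y)=0$. By induction and passage to colimits, $\epsilon_{C\sma MU}$ is an isomorphism. Since $MU$ is a retract of $C\sma MU$, so is $\epsilon_{MU}$. The target of $\epsilon_{MU}$ is the ring of functions on the complement of $V(p,a_1,\dots,a_n)$ in $\Spec\Lambda$, which is $\Lambda$. The edge homomorphism is multiplicative, and naturality for the unit maps $MU\to MU\sma MU$ shows that it preserves the coaction. Thus $eo$ is a model.

Let $R$ be any $A_\infty$ model. Then $E_*R\cong\Lambda_E$, so $L_ER\simeq T$. The resulting $A_\infty$ map $R\to T$ lifts to $eo$, and the lift induces the identity of $\Lambda$ on $MU$-homology. Both spectra are connective, so it is an equivalence.

It remains to prove homotopy commutativity. Let $T_0$ be the fiber of $T\to EO_{p-1}$, so that $E_*T_0=\Sigma^{-1}\cQ$. The commutator $T\sma T\to T$ lifts to $T_0$, because $EO_{p-1}$ is commutative. In the Adams spectral sequence, the contributions to $[T\sma T,T_0]$ come from the groups
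\[
\Ext^s_X(\cF,\Sigma^{-s-1}\cQ),
\]
where $\cF$ is the pullback to $X$ of $E_*(T\sma T)$. Sparseness forces $s\ge q-1>n$, and then Lemma~\ref{dim} shows that these groups vanish. So $T$ is homotopy commutative, and therefore so is $eo$. This reduces Theorem~\ref{main} to Lemma~\ref{gap}.

\section{Proof of Lemma~\ref{gap}}\label{gapsec}

We compare the Adams spectral sequence of $T$ with that of $EO_{p-1}$, which is the homotopy fixed point spectral sequence for $G$. The latter was computed by Hopkins and Miller; see \cite[\S2]{Nave}. In positive filtration its $E_2$ page agrees with
\[
\bF_p[\alpha,\beta,\Delta^{\pm1}]/(\alpha^2),\qquad|\alpha|=(1,q),\quad|\beta|=(2,pq),\quad|\Delta|=(0,pnq).
\]
The differentials are linear over $\alpha$, $\beta$, and $\Delta^{\pm p}$. Up to units they are generated by
\[
d_{q+1}\Delta=\alpha\beta^n,\qquad d_{2n^2+1}(\alpha\Delta^n)=\beta^{n^2+1},
\]
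and $E_\infty$ vanishes above filtration $2n^2$.

Let $\rho$ be the map of spectral sequences. We need two facts about it on $E_2$.
\begin{enumerate}
\item[(a)] It is an isomorphism for $s\ge q$. Indeed, $H^{s,*}(X,\cQ)=0$ for $s>n$ by Lemma~\ref{dim}, and $q\ge n+2$.
\item[(b)] It is injective for $s\ge1$ and $t\ge-nq$. In this range, $H^{s,t+nq}(Y)$ and $H^{s+1,t+pq}(Y)$ vanish by \eqref{Y}, so multiplication by $b$ is injective on $H^{s,t}(X)$. Iterating brings us into the range of (a).
\end{enumerate}

Now consider the stems $-nq\le t-s\le-1$. There $H^{0,t}(X)=0$, and (b) applies to all other classes. A monomial $\alpha^\varepsilon\beta^i\Delta^j$ has $t=(\varepsilon+pl)q$, where $l=i+nj$. If $l<0$, its stem is less than $-nq$. Writing $\gamma=\beta^n\Delta^{-1}$, the monomials in our range are therefore
\[
\gamma^c\ \text{ and }\ \alpha\gamma^c\qquad(1\le c\le n),
\]
which have $l=0$, and monomials with $l>0$, which have $s>t\ge pq$. All of these have $s\ge q$, so by (a) they give a basis of the $E_2$ page for $T$ in this range. We show that none survives.

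By sparseness, the first possible differential is $d_{q+1}$. By (a), $d_{q+1}\gamma^c$ is a unit times $\alpha\gamma^{c+1}$ for $1\le c\le n$. This leaves only $\alpha\gamma$ among the classes with $l=0$. Its image $\alpha\Delta^n\cdot\beta^n\Delta^{-p}$ supports a nonzero $d_{2n^2+1}$, so it is not a permanent cycle.

By (a), $\rho$ is an isomorphism on $E_{q+2}$ in filtration at least $2q+1$. The target has no differentials $d_r$ with $q+1<r<2n^2+1$. By induction on $r$, the source has no such differentials landing in this range, and $\rho$ is still an isomorphism there on $E_{2n^2+1}$.

Let $w$ be a permanent cycle of filtration $s>pq$. Then $\rho w$ is a boundary. If it is a $d_{q+1}$-boundary, then so is $w$, by (a). Otherwise $\rho w=d_{2n^2+1}v'$, where $v'$ has filtration $s-2n^2-1\ge q$. By (a), $v'=\rho v$ for a $d_{q+1}$-cycle $v$. By the previous paragraph, $v$ survives to $E_{2n^2+1}$ and $d_{2n^2+1}v=w$. This proves Lemma~\ref{gap} and completes the proof of Theorem~\ref{main}.

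\section{Proof of Theorem~\ref{comm} for $p\ge11$}\label{neg}

Both halves of Theorem~\ref{comm} depend on what happens when two roots collide. For the moment let $p\ge5$, and put
\[
c=\frac n2-1=\frac{p-3}2.
\]
Near a point where $f$ has one double root and no other multiple roots, $X$ has \'etale coordinates $\delta,\tau_1,\dots,\tau_{n-2}$ such that $f=(x^2-\delta)g(x)$. Adjoin $s$ with $s^n=\delta$.

\begin{lem}\label{collide}
On this cover, the $\chi$-part of the Jacobian has good reduction along $s=0$. Its restriction to $s=0$ is the product of the $\chi$-part for $y^n=x^2g(x)$ and a factor of rank one with no holomorphic forms. In characteristic zero, its period map is \'etale with respect to the coordinates $s^c,\tau_1,\dots,\tau_{n-2}$ if $c\mid n$, and in all cases its Kodaira--Spencer determinant vanishes to order $c-1$ along $s=0$.
\end{lem}

\begin{proof}
The substitution $x=s^{n/2}x'$, $y=sy'$ produces a semistable model. Its fiber over $s=0$ consists of the normalization of $y^n=x^2g(x)$ and the curve $y'^n=g(0)(x'^2-1)$, meeting in two points. The group $\mu_n$ acts on the toric part of $\mathrm{Pic}^0$ by the quadratic character, which is not $\chi$. This gives the first two statements.

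The last statement can be checked over $\mathbb C$. There the period map is given by the ratios of the integrals of $dx/y$ between roots. Since $dx/y=s^c\,dx'/y'$, the integral from $-\sqrt\delta$ to $\sqrt\delta$ is $s^c$ times an invertible function of $\delta$ and $\tau$. The remaining periods can be chosen holomorphic in $\delta$ and $\tau$. They restrict to the periods of $y^n=x^2g(x)$, whose ratios are coordinates on $s=0$ by Proposition~\ref{curves}. Compare \cite[\S9]{DM}.
\end{proof}

Let $K$ denote $p$-adic $K$-theory, and write $K^\vee_*$ for $K(1)$-localized $K$-homology. Let $\Ig$ be the affine $p$-adic formal scheme of points of $X$ together with an isomorphism $F\cong\hat\bG_m$. It is pro-\'etale over the ordinary locus, and $K_0^\vee R=\cO(\Ig)$ for any model $R$. Let $\Ig^\circ$ be its part over $X^\circ$. By Proposition~\ref{curves}, $\Ig^\circ$ is formally \'etale over the moduli stack of $p$-divisible groups. So it has a unique lift of Frobenius $\psi$ for which the identification
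\[
\psi^*\bG\cong\bG/\mu_p
\]
lifts from characteristic $p$.

Suppose now that $R$ is an $E_7$ model. We claim that
\begin{equation}\label{regular}
\psi(\cO(\Ig))\subset\cO(\Ig)+p^4\cO(\Ig^\circ).
\end{equation}

The space of unordered configurations of $p$ points in $\mathbb R^7$ is stably and $p$-locally the $3q$-skeleton of $B\Sigma_p$ \cite[III.5]{CLM}. Its $K_0(-;\bZ/p^3)$ surjects onto that of $B\Sigma_p$. Consequently the $K(1)$-local operation $\theta$ is defined modulo $p^3$ for $E_7$ ring spectra, naturally in $E_7$ maps.

Theorems~\ref{GH} and~\ref{vanish}(2) give an $E_7$ map $R\to LT$ realizing completion at $x_0$. On $K_0^\vee LT$, the operation $a\mapsto a^p+p\theta(a)$ is the lift of Frobenius that classifies the quotient by $\mu_p$ \cite{AHS}. The map $\cO(\Ig^\circ)\to K_0^\vee LT$ therefore intertwines it with $\psi$. This map is injective modulo $p$, because it is a flat base change of a dominant map to the integral stack $X_1$. Naturality of $\theta$ modulo $p^3$ now gives \eqref{regular}.

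To contradict this, choose an ordinary point over $k=\bar\bF_p$ as in Lemma~\ref{collide}. Put
\[
S=W(k)[[\delta,\tau_1,\dots,\tau_{n-2}]],\qquad S'=S[s].
\]
The map $\psi$ extends, with the same defining property, to the $p$-completions of $S[\delta^{-1}]$ and $S'[s^{-1}]$. A lift of Frobenius is given on power series by Taylor's formula in terms of its values on coordinates, and we may choose coordinates for $S$ from $\cO(\Ig)$. So \eqref{regular} implies that $\psi(S)\subset S+p^4S[\delta^{-1}]^\wedge_p$.

By Lemma~\ref{collide}, $\bG$ extends to an ordinary $p$-divisible group over $S'$. Let $\kappa_1,\dots,\kappa_{n-2},\kappa$ be its Serre--Tate parameters \cite{Katz}, with $\kappa$ belonging to the rank one factor. Along $s=0$ we have $\kappa=1$, and the $\kappa_i-1$ are coordinates by Proposition~\ref{curves}. We may thus take $s$ and the $\kappa_i-1$ as coordinates on $S'$. The Kodaira--Spencer determinant is then a unit times $\partial\kappa/\partial s$.

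This determinant is invertible in $S'[s^{-1}]$, and $S'$ is factorial. By Lemma~\ref{collide} it is therefore a unit times $s^{c-1}$. Since $c<p$, it follows that $\kappa-1$ is a unit times $s^c$.

The isomorphism $\psi^*\bG\cong\bG/\mu_p$ shows that $\psi(\kappa)/\kappa^p$ is a $p^i$-th power for every $i$. It is also $1$ modulo $p$, so it equals $1$. Choose a Lubin--Tate coordinate on $\hat\bG_m$ over $\bZ_p$ with
\[
[p](\zeta)=\zeta^p+p\zeta,\qquad[\lambda](\zeta)=\lambda\zeta\quad(\lambda\in\mu_n),
\]
and let $\zeta\in S'$ be its value at $\kappa$. Then $\psi(\zeta)=\zeta^p+p\zeta$.

The Galois group $\mu_n$ of $S'$ over $S$ acts on the rank one factor by a character, so $\zeta$ is an eigenvector. The unit $\zeta/s^c$ is then invariant, so it lies in $S$, where it has a $c$-th root. After multiplying $s$ by this root and adjusting $\delta=s^n$, we have $\zeta=s^c$. Hence
\begin{equation}\label{pole}
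\psi(\delta)=\delta^p(1+p\delta^{-c})^{n/c}=\sum_{i\ge0}\binom{n/c}{i}p^i\delta^{p-ic}.
\end{equation}

The terms with $i\le2$ lie in $S$, since $p-2c=3$. The binomial coefficient for $i=3$ is a unit, since $n/c\equiv2/3$ modulo $p$. The exponent in that term is $p-3c=(9-p)/2$, which is negative for $p\ge11$. This contradicts \eqref{regular}, so there is no $E_7$ model at these primes.

\section{Proof of Theorem~\ref{comm} for $p\le7$}\label{pos}

The case $p=3$ is $tmf_{(3)}$, so let $p$ be $5$ or $7$. Then $n/c$ is an integer, namely $4$ or $3$, and \eqref{pole} has no pole. This lets us apply Lurie's theorem to a cover of $X$ branched along the discriminant. We base change all stacks to $\bZ_p$.

Let $X'\subset X$ be the open substack where every root has multiplicity less than $n$. It is a smooth Deligne--Mumford stack. In characteristic $p$ its complement is the single point $x^n(x-1)$, which is ordinary.

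The only primitive characters of $\mu_n$ are $\chi^{\pm1}$. Over $X^\circ$, the primitive part $P$ of the Jacobian is an abelian scheme of dimension $n$. It has an action of $\bZ[\zeta_n]$ of signature $(1,n-1)$ and a polarization of degree prime to $p$, and $P[p^\infty]=\bG\times\bG^\vee$.

Let $\Sh$ be the moduli stack of such polarized abelian schemes. It is smooth, and its $p$-completion is formally \'etale over the moduli stack of $p$-divisible groups by the Serre--Tate theorem; see \cite{BL}. Let $\Sh_{11}\to\Sh$ be the scheme classifying full level $11$ structures, with Galois group $H$. The rank one summand $\omega$ of the Hodge bundle has positive degree on each complete curve in $\Sh_{11}$, since the ample determinant of the Hodge bundle is numerically equivalent to $\omega^2$. Let $\tilde X$ be the normalization of $X'$ in $X^\circ\times_{\Sh}\Sh_{11}$.

\begin{lem}\label{period}
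The period map extends to an \'etale map $\tilde X\to\Sh_{11}$. On the $p$-completion of $\tilde X$, the formal group of $\bG$ is $F$.
\end{lem}

\begin{proof}
Consider a point of $X'$ over a discrete valuation ring, with generic point in $X^\circ$. After an extension, the curve has a semistable model that is a tame $\mu_n$-cover of a stable pointed curve of genus zero. Each node of the latter separates off a cluster of fewer than $n$ roots, so $\chi$ is ramified there. Thus $\chi$ does not occur in the homology of the dual graph, and $P$ has good reduction. The $\chi$-forms on the special fiber are spanned by $dx/y$ on the component over the original $x$-line. So $dx/y$ generates $\omega$.

Work on an \'etale chart of $\tilde X$, and let $Z$ be the normalized closure of the graph of the period map. By the previous paragraph and the valuative criterion, $Z$ is proper over the chart. The two pullbacks of $\omega$ to $Z$ agree in codimension one, and hence agree. A complete curve in a fiber over the chart would have $\omega$ both trivial and of positive degree, so there is none. By Zariski's main theorem, $Z$ is isomorphic to the chart, and the period map extends.

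The extension is \'etale over $X^\circ$ by Proposition~\ref{curves}. The remaining points of codimension one lie over $\delta=0$ in characteristic zero. There the monodromy on $P[11]$ has order $n/c$, so $s^c=\delta^{c/n}$ is a coordinate on $\tilde X$, and the map is \'etale by Lemma~\ref{collide}. A map of finite type from a normal scheme to a regular scheme that is \'etale in codimension at most one is \'etale \cite{Stacks}.

Finally, the isomorphism of formal groups over $X^\circ$ has a derivative that extends to a unit. By using logarithms we see that its coefficients are regular after inverting $p$. They are integral because the discriminant is not a zero divisor modulo $p$.
\end{proof}

At a point of $X'\setminus X^\circ$ in characteristic $p$, both the connected and the \'etale parts of $\bG$ have height less than $p-1$. Neither has an automorphism of order $p$. The inertia groups of $H$ acting on $\tilde X$ over $X'$ therefore have order prime to $p$ there. So after $p$-completion, $[\tilde X/H]\to\cM$ is tame, and the derived pushforward of its structure sheaf to $X'$ is $\cO$.

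Using prime avoidance and norms from $Y$, choose homogeneous translation invariant polynomials $g_1,\dots,g_n$ that vanish outside $X'$ and have no common zero on the special fiber of $X'$. This is possible because that fiber has dimension $n-1$.

For a nonempty subset $I\subset\{1,\dots,n\}$, put $g_I=\prod_{i\in I}g_i$. The stack $\tilde X[g_I^{-1}]$ is an algebraic space, being \'etale over a scheme with trivial generic stabilizers. It has a finite cover by an affine scheme, pulled back from $Y$, so it is affine by Chevalley's theorem.

Lurie's theorem \cite[\S8.1]{BL}, \cite{Davies} provides a sheaf of $p$-complete, even, weakly periodic $E_\infty$ ring spectra on the \'etale site of $\Sh^\wedge_p$, realizing the formal group of $\bG$. Evaluate it on $\tilde X[g_I^{-1}]$ and take homotopy fixed points for $H$. Call the result $N_I$, and put $N=\lim_IN_I$. By Theorem~\ref{MM},
\[
E_*(N_I/p^i)=\Lambda_E[g_I^{-1}]/p^i,\qquad K^\vee_0N_I=\cO(\Ig[g_I^{-1}]).
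\]

We fill in the missing point $K(1)$-locally. It has codimension $n-1\ge2$ in the special fiber, so $\cO(\Ig)=\lim_IK_0^\vee N_I$. This makes $\cO(\Ig)$ a $\theta$-algebra with Adams operations.

We use the $K(1)$-local $E_\infty$ obstruction theory of \cite{GH}, as reviewed in \cite[\S5]{LN} and \cite[\S3]{Sz}. It has the same form as Theorem~\ref{GH}, and the group $D^{s,t}$ contributes to $\pi_{t-s}$ of a mapping space. For a formally smooth $\theta$-algebra, $D^{s,t}$ is computed from a two-term complex for $\theta$ and the continuous cohomology of $\bZ_p^\times$, so it vanishes for $s>2$. Here it also vanishes unless $q\mid t$, because $\mu_n\subset\bZ_p^\times$ acts trivially on $\Ig$.

There is therefore a $K(1)$-local $E_\infty$ ring spectrum $B$ with $K_0^\vee B=\cO(\Ig)$. The space of $E_\infty$ maps $B\to L_{K(1)}N_I$ realizing restriction is $(q-3)$-connected. The indexing poset has dimension $n-1\le q-2$, so these maps can be chosen coherently. Define
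\[
T_p=B\times_{L_{K(1)}N}N.
\]
After applying $E_*(-/p^i)$, the diagram defining $T_p$ becomes the \v Cech diagram for the cover of $\Spec\Lambda_E/p^i$ by the loci where $v_1,g_1,\dots,g_n$ are invertible. So the $p$-completion of $E\sma T_p$ has homotopy $(\Lambda_E)^\wedge_p$.

Finally we undo the completion. The rational homotopy of each term of this diagram is given by the sections of the powers of $\omega$, and lies in degrees divisible by $q$. The Mayer--Vietoris spectral sequence has only $n+1$ columns, so it collapses rationally. Thus every translation invariant element of $A\otimes\bQ$ lifts to $\pi_*T_p\otimes\bQ$.

These invariants form a polynomial ring. Let $T_\bQ$ be the free rational $E_\infty$ ring spectrum on its generators, map it to $T_p\otimes\bQ$ by such lifts, and put
\[
T'=T_\bQ\times_{T_p\otimes\bQ}T_p.
\]
The arithmetic square for $E\sma T'$ induces on homotopy the inclusions of $\Lambda_E\otimes\bQ$ and $(\Lambda_E)^\wedge_p$ in $(\Lambda_E)^\wedge_p\otimes\bQ$. So $T'$ is an $E$-local $E_\infty$ ring spectrum with $E_*T'\cong\Lambda_E$ as comodule algebras. By Section~\ref{pf}, $T'\simeq T$, and $eo_{p-1}\simeq\tau_{\ge0}T'$ is an $E_\infty$ ring spectrum. This completes the proof of Theorem~\ref{comm}.

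\end{document}
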